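\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\newtheorem{rem}[Thm]{Remark}

\begin{document}

\title{N\'eel order in the half-filled Kondo lattice model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the half-filled spin-$1/2$ Kondo lattice model on $\mathbb{Z}^d$, $d\ge3$, with a small exchange coupling $J\neq0$ of either sign. Antiferromagnetic long range order is proved at every positive temperature below a constant times $J^2\log(1/|J|)$. At these temperatures and in the ground state, the spontaneous staggered magnetization is close to $1/2$. This establishes the magnetic phase predicted by Doniach.
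\end{abstract}

\section{Introduction and results}

The Kondo lattice is the basic model of heavy fermion compounds. Its localized spins interact only through the conduction electrons. In 1977, Doniach \cite{Doniach} argued that the spins are screened at strong coupling, whereas at weak coupling the induced RKKY interaction orders them antiferromagnetically. At half filling, this picture is supported by Monte Carlo simulations \cite{Assaad} and series expansions \cite{ZO}. A proof of the ordered phase on the cubic lattice has been missing.

Most rigorous results on the half-filled model come from Lieb's spin reflection positivity \cite{Lieb}. Yanagisawa and Shimoi \cite{YS}, Shen \cite{Shen} and Tsunetsugu \cite{Tsunetsugu} determined the degeneracy and the total spin of the ground state, and Miyao and Tominaga \cite{MT} included phonons. These results yield long range order only if the two sublattices differ macroscopically in size. The infrared bounds of Dyson, Lieb and Simon \cite{DLS} are not available, because spatial reflection positivity for fermions requires a flux $\pi$ through each plaquette \cite{LiebFlux}.

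Recently, continuous symmetry breaking was proved for two other quantum models without spatial reflection positivity. One is the Heisenberg ferromagnet \cite{OpenAI}. The other is the half-filled Hubbard model at strong coupling, for which Mishra and Senthilkumar \cite{MS} obtained N\'eel order in the ground state for $d\ge2$ and at positive temperature for $d\ge4$. Their argument starts from a comparison with the nearest neighbor Heisenberg antiferromagnet. The weakly coupled Kondo lattice admits no such comparison, since its conduction band has a Fermi surface.

Here we prove N\'eel order in the weakly coupled Kondo lattice model for all $d\ge3$ (Theorems \ref{Pin} and \ref{Neel}), and we identify the temperature scale at which the ordered moment saturates (Theorem \ref{Upper}). The main new tool is a differential inequality (Proposition \ref{Key}). It shows that nearly polarized spins lose little of their stiffness when an external field is removed. This lets us follow the ordered state continuously from a strong field down to zero field.

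Let $\Lambda=(\mathbb{Z}/L\mathbb{Z})^d$ with $L$ even, and let $\gamma_x=(-1)^{x_1+\dots+x_d}$. The Kondo lattice Hamiltonian is
\begin{align}
H=\sum_{x,y\in\Lambda}K_{xy}\,c_x^*c_y+J\sum_{x\in\Lambda}\mathbf{S}_x\cdot\mathbf{s}_x ,
\end{align}
where $K_{xy}=-1$ for nearest neighbors and $K_{xy}=0$ otherwise. The spinor $c_x=(c_{x\uparrow},c_{x\downarrow})^{\mathsf T}$ consists of the electron annihilation operators, $s_x^{(\alpha)}=\frac12c_x^*\sigma^{(\alpha)}c_x$ with the Pauli matrices $\sigma^{(\alpha)}$, and $\mathbf{S}_x$ is a spin $1/2$. We write $S^{(\pm)}=S^{(1)}\pm iS^{(2)}$, and likewise for $\mathbf{s}$. The Hilbert space is the electron Fock space tensored with $(\mathbb{C}^2)^{\otimes\Lambda}$.

For a staggered field $h\in[0,1]^\Lambda$, we set
\begin{align}
H_h=H-\sum_{x}h_x\gamma_xS_x^{(3)},\qquad
\la A\ra_{\beta,h}=\frac{\Tr\,Ae^{-\beta H_h}}{\Tr\,e^{-\beta H_h}}.
\end{align}
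The ground state expectation $\la\cdot\ra_{\infty,h}$ is the limit $\beta\to\infty$. By hole-particle symmetry, $\la c_x^*c_x\ra_{\beta,h}=1$, so the band is half filled.

Our first theorem says that a field on one cube of fixed size polarizes the whole lattice. Let $R=\lceil|J|^{-3}\rceil$.

\begin{Thm}\label{Pin}
Let $d\ge3$ and $0<\eps\le1/6$. There are $J_0,\kappa>0$, depending only on $d$ and $\eps$, with the following property. Suppose that
\begin{align}
0<|J|\le J_0,\qquad 0\le\beta^{-1}\le\kappa J^2\log(1/|J|),\label{Range}
\end{align}
and that $L\ge L_0(d,J)$. If $h\in[0,1]^\Lambda$ equals $1$ on some cube of side $R$, then
\begin{align}
\gamma_x\la S_x^{(3)}\ra_{\beta,h}\ge\tfrac12-\eps\qquad\text{for all }x\in\Lambda.
\end{align}
\end{Thm}

Let $\mathbf{M}=\sum_x\gamma_x\mathbf{S}_x$. The spontaneous staggered magnetization is
\begin{align}
m_*(\beta)=\lim_{\lambda\downarrow0}\,\liminf_{L\to\infty}|\Lambda|^{-1}\la M^{(3)}\ra_{\beta,\lambda\one_\Lambda}.
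\end{align}

\begin{Thm}\label{Neel}
Let $d,\eps,J_0,\kappa$ be as in Theorem \ref{Pin}, and assume \eqref{Range}. Then
\begin{align}
m_*(\beta)\ge\tfrac12-\eps.\label{SSB}
\end{align}
If $\beta<\infty$, the Gibbs state in zero field has N\'eel long range order:
\begin{align}
|\Lambda|^{-2}\la\mathbf{M}\cdot\mathbf{M}\ra_{\beta,0}\ge(\beta R^d)^{-1}\qquad\text{for all }L\ge L_0.\label{LRO}
\end{align}
\end{Thm}

\begin{rem}\label{Rem}{\rm
\begin{itemize}
\item[(i)] In particular, $m_*(\infty)\to1/2$ as $J\to0$.
\item[(ii)] For large $J>0$, $H$ is a small perturbation of independent on-site singlets, and convergent expansions \cite{DFF} give a nonmagnetic ground state. Thus Doniach's two regimes are different phases.
\item[(iii)] The bound \eqref{SSB} also holds if the electron number is fixed to be $|\Lambda|$; see Section \ref{PfNeel}.
\item[(iv)] The right hand side of \eqref{LRO} vanishes as $\beta\to\infty$, so for the ground state our results are Theorem \ref{Pin} and \eqref{SSB}. The square lattice is not covered. $\diamondsuit$
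\end{itemize}}
\end{rem}

Our last theorem shows that the temperature scale in \eqref{Range} is optimal for \eqref{SSB}.

\begin{Thm}\label{Upper}
Let $d\ge3$. There is a constant $C=C(d)$ such that
$m_*(\beta)\le C\beta J^2\log(1/|J|)$
for all sufficiently small $|J|>0$ and all $\beta\ge2/|J|$.
\end{Thm}

\section{Proofs}

We write $j=|J|$ and take $j$ small. It suffices to treat $\beta<\infty$, because the bounds needed for $\beta=\infty$ are uniform in $\beta$. The constants $c,C,c_1,C_1>0$ depend only on $d$. The symbol $o(1)$ refers to $j\to0$ and is uniform in $L\ge L_0$, $\beta$, $h$ and the sites.

We abbreviate $\la\cdot\ra=\la\cdot\ra_{\beta,h}$, denote its density matrix by $\rho$, and put $A(\tau)=e^{\tau H_h}Ae^{-\tau H_h}$. The inner product and norm of $\ell^2(\Lambda)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. The pointwise maximum is denoted by $\vee$.

\subsection{Preliminaries: Positivity and concavity}

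Let $\partial_x=\partial/\partial h_x$, and define
\begin{gather}
m_x=\gamma_x\la S_x^{(3)}\ra,\qquad q_x=\tfrac12-m_x,\qquad w_x=\sqrt{1-4m_x^2}\le2\sqrt{q_x},\\
G_{xy}=\gamma_x\gamma_y\int_0^\beta\la S_x^{(1)}(\tau)S_y^{(1)}\ra\,d\tau,\qquad G^{\parallel}_{xy}=\partial_ym_x.
\end{gather}
The susceptibility matrices $G$ and $G^\parallel$ are real, symmetric and positive semidefinite. Rotating the field about the second axis gives the Ward identity
\begin{align}
Gh=m.\label{Ward}
\end{align}

We recall the representation behind spin reflection positivity. Let $\varsigma=J/j$. Regard $\mathbf{S}_x$ as the spin of a singly occupied orbital $f_{x\sigma}$, and substitute $c_{x\downarrow}\to-\varsigma\gamma_xc_{x\downarrow}^*$ and $f_{x\downarrow}\to\gamma_xf_{x\downarrow}^*$. The Fock space factorizes as $\mathfrak{F}\otimes\mathfrak{F}$ according to the spin. Here $\mathfrak{F}$ is a spinless Fock space with real annihilation operators $a_x,f_x$ and number operator $N$. Conjugation by $(-1)^{N(N-1)/2}\otimes1$ removes the parity factors. With $n_x=f_x^*f_x$ and $n_x'=a_x^*a_x$, we obtain
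\begin{align}
\gamma_xS_x^{(-)}&=B_x:=f_x\otimes f_x,& S_x^{(3)}&=\tfrac12(n_x\otimes1+1\otimes n_x-1),\nonumber\\
-\varsigma\gamma_xs_x^{(-)}&=a_x\otimes a_x,& s_x^{(3)}&=\tfrac12(n_x'\otimes1+1\otimes n_x'-1).\label{Rep}
\end{align}
The hopping term becomes $\hat K\otimes1+1\otimes\hat K$, where $\hat K=\sum K_{xy}a_x^*a_y$. The physical space is the range of $\Pi=\prod_x\Pi_x$, where $\Pi_x=n_x\otimes n_x+(1-n_x)\otimes(1-n_x)$.

As in \cite{Assaad}, we generate the exchange from a hybridization. Let $k_x=a_x^*f_x+\varsigma f_x^*a_x$. Then $\Pi(k_x\otimes1)\Pi=\Pi(1\otimes k_x)\Pi=0$, and
\begin{align*}
\Pi(k_x\otimes k_x)\Pi&=-2\varsigma\big(S_x^{(1)}s_x^{(1)}+S_x^{(2)}s_x^{(2)}\big)\Pi,\\
\tfrac12\Pi(k_x^2\otimes1+1\otimes k_x^2)\Pi&=\varsigma\big(\tfrac12-2S_x^{(3)}s_x^{(3)}\big)\Pi.
\end{align*}
Hence, for $\eta^2=\delta j/2$,
\begin{align}
\Pi(e^{\eta k_x}\otimes e^{\eta k_x})\Pi=e^{-\delta J(\mathbf{S}_x\cdot\mathbf{s}_x-1/4)}\Pi+O(\delta^{3/2}).\label{Gate}
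\end{align}

\begin{lemm}\label{Pos}
For $0\le\tau\le\beta$, the numbers $\gamma_x\gamma_y\la S_x^{(\pm)}(\tau)S_y^{(\mp)}\ra$ and $\gamma_x\gamma_y\la s_x^{(\pm)}(\tau)s_y^{(\mp)}\ra$ are nonnegative. In particular, $G_{xy}\ge0$.
\end{lemm}
{\it Proof.} By \eqref{Gate} and the product formula, $e^{-\tau H_h}\Pi$ is a limit of sums of operators $A\otimes A$ with $A$ real. The inserted operators have the same form by \eqref{Rep}, and $\Tr(A\otimes A)=(\Tr A)^2\ge0$. $\Box$
\medskip

Let all $h_x>0$. Then $0<m_x<1/2$, and $P_{xy}=G_{xy}h_y/m_x$ is a stochastic matrix. For $\vphi\in\mathbb{R}^\Lambda$, we set $\Var_x(\vphi)=(P\vphi^2)_x-(P\vphi)_x^2$ and
\begin{align}
\E_h(\vphi)=\frac12\sum_{x,y}h_xh_yG_{xy}(\vphi_x-\vphi_y)^2=\sum_xh_xm_x\vphi_x^2-(h\vphi,Gh\vphi).\label{Dir}
\end{align}
This form measures the stiffness against tilting the field at $x$ by the angle $\vphi_x$. Note that
\begin{align}
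\sum_xh_xm_x\big\{(\vphi-P\vphi)_x^2+\Var_x(\vphi)\big\}=2\E_h(\vphi).\label{Sum}
\end{align}

\begin{Prop}\label{Key}
Let all $h_x>0$. For all $x,y\in\Lambda$ and $\vphi,v\in\mathbb{R}^\Lambda$,
\begin{align}
|G^\parallel_{xy}|&\le w_xG_{xy},\label{K1}\\
\partial_x\E_h(\vphi)&\le m_x\big\{(\vphi-P\vphi)_x^2+w_x\Var_x(\vphi)\big\},\label{K2}\\
-\partial_x(v,Gv)&\le(Gv)_x^2/m_x+2w_x\big(G(v^2/h)\big)_x.\label{K3}
\end{align}
\end{Prop}

Step 1 below is a Lee--Yang theorem. Such theorems for fermions are proved in \cite{RMZT}. Our route through squared determinants is that of \cite[Lemma 2.3]{MS}, where \eqref{K1} without the factor $w_x$ is obtained for the Hubbard model. The small factor $w_x$ comes from Step 2.
\medskip

\noindent{\it Proof. Step 1: Zeros.}
Let $\mathcal{P}$ consist of $0$ and the polynomials that do not vanish when all variables have positive real part. This class is closed under positive rescaling and identification of variables. By Hurwitz's theorem, it is also closed under limits of bounded degree and under setting a variable equal to $0$.

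Moreover, $\mathcal{P}$ is preserved by $\partial_z$ and by $1+u\,\partial_z\partial_{z'}$ for $u\ge0$ \cite{LS}. Indeed, if $0\ne p\in\mathcal{P}$, then factorization in $z$ gives $\mathrm{Re}(\partial_zp/p)\ge0$. By the open mapping theorem, $\partial_zp/p$ vanishes identically or has positive real part. Applying this twice, we see that $\partial_{z'}\partial_zp/p$ is never a negative number.

Consider a product of factors of the types
\begin{align*}
U\otimes U,\qquad 1+zB_x^*,\qquad 1+z'B_x,
\end{align*}
where each $U$ is the exponential of a real, number conserving quadratic operator and each of the other factors has its own variable. We claim that its trace is in $\mathcal{P}$. Let $U_0$ be the ordered product of the $U$'s, and suppose that $\Tr\,U_0\neq0$. By Wick's theorem and the Cauchy--Binet formula, the trace equals
\begin{align*}
(\Tr\,U_0)^2\sum_{|I|=|I'|}z^Iz'^{I'}(\det\Gamma_{I,I'})^2=(\Tr\,U_0)^2\det(1+z\Gamma z'\Gamma^{\mathsf T}).
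\end{align*}
Here $\Gamma$ is the real matrix of contractions, and $z,z'$ are diagonal matrices. The determinant is nonzero, because $z^{-1}+\Gamma z'\Gamma^{\mathsf T}$ has positive definite Hermitian part. If $\Tr\,U_0=0$, we insert $e^{uN}\otimes e^{uN}$ and let $u\to0$.

By the closure properties, the claim remains true if we also allow the factors $B_xB_x^*$, $1+uB_x^*B_x$ and
\begin{align*}
\Pi_x=\lim_{u\to\infty}(e^{-un_x}\otimes e^{-un_x})\big(1+(e^{2u}-1)B_x^*B_x\big).
\end{align*}
For $\delta=\beta/n$, set
\begin{align*}
T_n=\Big[(e^{-\delta\hat K}\otimes e^{-\delta\hat K})\prod_y\Pi(e^{\eta k_y}\otimes e^{\eta k_y})\Pi\,(1+\tfrac\delta2h_y^+B_y^*)(1+\tfrac\delta2h_y^-B_y)\Big]^n.
\end{align*}
On the range of $\Pi$, we have $(1+tB_x^*)B_xB_x^*(1+t^{-1}B_x)=1+tB_x^*+t^{-1}B_x$. Therefore, for large $n$,
\begin{align*}
p_n(h^+,h^-,t)=\Tr\big[(B_x+t+t^2B_x^*)T_n\big]
\end{align*}
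is a nonzero element of $\mathcal{P}$. Its coefficients are sums of squares. By particle number conservation, each of its monomials satisfies $\deg_{h^+}-\deg_{h^-}+\deg_t=1$.
\medskip

\noindent{\it Step 2: Concavity.}
Put $z=(h^+,1/h^-)$. After multiplication by $\prod_y(h_y^-)^{-n}$, $p_n$ becomes a homogeneous polynomial $\tilde p_n(z,t)\in\mathcal{P}$. By homogeneity, it has no zeros when all variables are in the upper half plane. Thus it is hyperbolic with respect to every positive vector, and it has only real roots in $t$ when $z>0$. G\aa rding's theorem \cite{Garding} states that the connected component of $\{\tilde p_n\neq0\}$ in real space containing such a vector is convex.

Let $m_x^+=\Tr B_x^*T_n/\Tr\,T_n$ and $m_x^-=\Tr B_xT_n/\Tr\,T_n$. For $z>0$, the largest root in $t$ is $-2\Psi_x$, where
\begin{align}
\Psi_x=\frac{m_x^-}{1+\sqrt{1-4m_x^+m_x^-}}.
\end{align}
The part of the above component with $z>0$ is $\{t>-2\Psi_x(z)\}$. Hence $\Psi_x$ is concave in $z$. Being nonnegative on the whole orthant, it is also nondecreasing in each component of $z$.

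As $n\to\infty$, both properties persist near $h^+=h^-=h$. In the limit, $m_x^\pm$ is the expectation of $\gamma_xS_x^{(\pm)}$ for the Hamiltonian $H-\frac12\sum_y\gamma_y(h_y^+S_y^{(+)}+h_y^-S_y^{(-)})$.
\medskip

\noindent{\it Step 3: Differentiation.}
Write $h^\pm=h+u\pm v$. The staggered field is then $h+u$ along the first axis and $iv$ along the second. By rotation invariance,
\begin{align*}
m_x^\pm=m_x+(G^\parallel u)_x\mp(Gv)_x-\tfrac12\partial_x(v,Gv)+O(\|u\|^2+\|u\|\|v\|+\|v\|^3).
\end{align*}
The first variation of $\log\Psi_x$ is thus $\{(Gv)_x+w_x^{-1}(G^\parallel u)_x\}/m_x$. Since $\Psi_x$ increases with $h_y^+$ and decreases with $h_y^-$, we get \eqref{K1}.

Next take $h^\pm=h(1+\zeta\vphi)^{\pm1}$, which is a straight line in $z$. Up to $O(\zeta^3)$, we have $u=\zeta^2h\vphi^2/2$ and $v=\zeta h\vphi-\zeta^2h\vphi^2/2$. Set
\begin{align*}
\Theta=(G^\parallel h\vphi^2)_x-(h\vphi,(\partial_xG)h\vphi)-m_x(P\vphi)_x^2.
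\end{align*}
To the same order,
\begin{align*}
m_x^+m_x^-=m_x^2+\zeta^2m_x\Theta,\qquad
\frac{m_x^-}{m_x}=1+\zeta(P\vphi)_x+\frac{\zeta^2}2\Big(\frac{\Theta}{m_x}-\Var_x(\vphi)\Big).
\end{align*}
Using $4m_x^2=1-w_x^2$, we find $\Psi_x''/\Psi_x=\Theta/(m_xw_x)-\Var_x(\vphi)$ at $\zeta=0$. Concavity gives
\begin{align}
\Theta\le m_xw_x\Var_x(\vphi).\label{Theta}
\end{align}
Differentiating \eqref{Dir} yields $\partial_x\E_h(\vphi)=m_x(\vphi-P\vphi)_x^2+\Theta$, which proves \eqref{K2}. Finally, \eqref{K3} follows from \eqref{Theta} with $\vphi=v/h$, from \eqref{K1}, and from $m_x\Var_x(\vphi)\le(Gh\vphi^2)_x$. $\Box$

\subsection{Preliminaries: The response of the conduction band}

In this subsection, $\beta\ge2/j$ and $h\in[0,1]^\Lambda$ is arbitrary. Fix $x\in\Lambda$. For $0\le t\le2/j$, define particle and hole orbitals by
\begin{align}
g_t=F_t(K)\delta_x,\qquad \hat g_t=F_t(-K)\delta_x,\qquad F_t(E)=\frac{e^{-tE}}{1+e^{-4E/j}}.
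\end{align}
Then $g_0+\hat g_0=\delta_x$ and $\hat g_t(y)=\gamma_x\gamma_yg_t(y)$. Also, $0\le F_t(E)\le e^{-t|E|}$, $|F_t'(E)|\le6/j$, and $F_t(E)\ge e^{-tE}/2$ for $E\ge0$.

As $L\to\infty$, the density of states of $K$ converges weakly to the $d$-fold convolution of the arcsine law. This has a density which is bounded below on $[-1,1]$. For $d\ge3$ it is also bounded above, since its Fourier transform is integrable. Therefore, for $L\ge L_0(d,J)$, Fourier transformation gives
\begin{align}
\frac c{1+t}\le\|g_t\|^2\le\frac C{1+t},\quad\|g_t\|_\infty\le\frac C{1+t},\quad\sum_y\mathrm{dist}(x,y)^2g_t(y)^2\le\frac C{j^2}.\label{Band}
\end{align}
The last bound uses Plancherel's theorem for difference quotients in momentum space. The RKKY kernel and its total weight are
\begin{align}
\chi_y=\int_0^{1/j}g_t(y)^2dt,\qquad X=\sum_y\chi_y.
\end{align}
By \eqref{Band}, $c\log(1/j)\le X\le C\log(1/j)$.

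For real $g$, let $c(g)=\sum_yg(y)c_y$ and $V(g)=\frac12\sum_yg(y)(\mathbf{S}_y\cdot\boldsymbol\sigma)c_y$. Then
\begin{align}
[H_h,c(g)]=-c(Kg)-JV(g).\label{Comm}
\end{align}
For fixed $\alpha$, the operators $2S_y^{(\alpha)}c_{y\sigma}$ obey the canonical anticommutation relations. Hence the components of $V(g)$ have norm at most $C\|g\|$.

\begin{lemm}\label{Pull}
Let $0\le t\le1/j$, and let $\psi$ be a component of $c(g_t)$ or of $c^*(\hat g_t)$. For every operator $A$, we have $|\la A\psi\ra|+|\la\psi^*A\ra|\le C\sqrt j\,\|A\|$.
\end{lemm}
{\it Proof.} By \eqref{Comm}, the derivative of $e^{-uH_h}c(g_{t+u})e^{uH_h}$ in $u$ is $Je^{-uH_h}V(g_{t+u})e^{uH_h}$. For $0\le u\le\beta/2$, H\"older's inequality gives $\|e^{-uH_h}Ae^{uH_h}\rho^{1/2}\|_{\rm HS}\le\|A\|$. Thus
\begin{align*}
\|c_\sigma(g_t)\rho^{1/2}\|_{\rm HS}\le\|g_{t+1/j}\|+Cj\int_0^{1/j}\|g_{t+u}\|\,du\le C\sqrt j.
\end{align*}
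The same computation applies to $c^*(\hat g_t)$. The Schwarz inequality completes the proof. $\Box$

\begin{lemm}\label{Resp}
Let $A$ act on the localized spin at $x$, with $\|A\|\le1$. Then
\begin{align}
\Big|\la As_x^{(\alpha)}\ra+J\sum_y\gamma_x\gamma_y\chi_y\la AS_y^{(\alpha)}\ra\Big|\le C(j+h_x).
\end{align}
\end{lemm}
{\it Proof.} Let $I_t=\frac12c^*(g_t)\sigma^{(\alpha)}c(\hat g_t)$. Then
\begin{align*}
s_x^{(\alpha)}=I_0+I_0^*+\tfrac12c^*(g_0)\sigma^{(\alpha)}c(g_0)+\tfrac12c^*(\hat g_0)\sigma^{(\alpha)}c(\hat g_0).
\end{align*}
Since $\sigma^{(\alpha)}$ is traceless, the two operators in the last term may be anticommuted. As $A$ commutes with the electrons, the last two terms contribute expressions $\la\psi^*A\psi'\ra$. These are $O(j)$ by the Hilbert--Schmidt bound just proved.

By \eqref{Comm}, $[H_h,I_t]=-\dot I_t+JE_t$, where
\begin{align*}
E_t=\tfrac12V^*(g_t)\sigma^{(\alpha)}c(\hat g_t)-\tfrac12c^*(g_t)\sigma^{(\alpha)}V(\hat g_t).
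\end{align*}
Since $\la[H_h,AI_t]\ra=0$, we have
\begin{align*}
\la AI_0\ra=\la AI_{1/j}\ra-\int_0^{1/j}\Big(\la[H_h,A]I_t\ra+J\la AE_t\ra\Big)dt.
\end{align*}
The first term is $O(j)$ by \eqref{Band}. In $\la[H_h,A]I_t\ra$, we move $c^*(g_t)$ to the left and apply Lemma \ref{Pull}. The only commutator comes from $\mathbf{s}_x$, so
\begin{align*}
|\la[H_h,A]I_t\ra|\le C\big\{(j+h_x)\sqrt j+j|g_t(x)|\big\}\|g_t\|.
\end{align*}
The integral of this bound is $O(j+h_x)$. In the first term of $E_t$, we move $c(\hat g_t)$ to the left. The anticommutator is $\frac12\sum_yg_t(y)\hat g_t(y)S_y^{(\alpha)}$. Hence Lemma \ref{Pull} gives
\begin{align*}
\la AE_t\ra=\tfrac12\sum_y\gamma_x\gamma_yg_t(y)^2\la AS_y^{(\alpha)}\ra+O(\sqrt j\,\|g_t\|).
\end{align*}
Consequently, $\la AI_0\ra=-\frac J2\sum_y\gamma_x\gamma_y\chi_y\la AS_y^{(\alpha)}\ra+O(j+h_x)$. The same formula holds for $\la AI_0^*\ra=\overline{\la A^*I_0\ra}$, because $A$ commutes with $S_y^{(\alpha)}$ for $y\ne x$ and $\chi_x\le C$. $\Box$

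\begin{lemm}\label{Cond}
If $x,y$ are nearest neighbors and $h_x=h_y=1$, then $G_{xy}\ge cj^2$.
\end{lemm}
{\it Proof.} Let $\gamma_x=1$, $b_x=S_x^{(+)}$ and $b_y=S_y^{(-)}$. For $z=x,y$, we have $[H_h,b_z]=-b_z+Jr_z$ with
\begin{align*}
r_x=-\tfrac12s_x^{(+)}+Y_xb_x,\qquad r_y=-\tfrac12s_y^{(-)}+Y_yb_y,
\end{align*}
where $Y_x=s_x^{(3)}+b_x^*s_x^{(+)}$ and $Y_y=-s_y^{(3)}+b_y^*s_y^{(-)}$. The operators at $x$ commute with those at $y$, so their correlations extend to continuous $\beta$-periodic functions. Using the commutator once at each site, we get $(1-\partial_\tau^2)\la b_x(\tau)b_y\ra=J^2\la r_x(\tau)r_y\ra$ on the circle.

The terms containing $Y_zb_z$ contribute $O(j)$ to $\la r_x(\tau)r_y\ra$. To see this, move $b_z$ cyclically to the right inside the trace by an imaginary time $t\in[0,\beta]$, keeping the other operators fixed. The resulting function $u(t)$ is continuous, since $b_z$ commutes with the operator at the other site. By H\"older's inequality, $|u|\le C$ and $|u'-u|\le Cj$. Hence $|u(0)|\le Ce^{-\beta}+Cj\le Cj$.

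Let $\Gamma$ be the periodic extension of $-\la s_x^{(+)}(\tau)s_y^{(-)}\ra$. We have shown that
\begin{align}
-\la b_x(\tau)b_y\ra=\frac{J^2}8\int_{\mathbb{R}}e^{-|t|}\Gamma(\tau-t)\,dt+O(j^3).\label{bb}
\end{align}
Here $\Gamma\ge0$ by Lemma \ref{Pos}, and $|\Gamma'|\le\|[H_h,s_x^{(+)}]\|\le C$. Inserting $c_x=c(g_0)+c(\hat g_0)$ in $s_x^{(+)}$ and using Lemma \ref{Pull}, we find
\begin{align*}
\Gamma(0)=-g_0(y)\hat g_0(y)+O(\sqrt j)=g_0(y)^2+O(\sqrt j).
\end{align*}
By cubic symmetry, $-2d\,g_0(y)=(\delta_x,KF_0(K)\delta_x)\ge c$. Thus \eqref{bb} is at least $cj^2$ for $0\le\tau\le1$. All other contributions to $G_{xy}$ are nonnegative by Lemma \ref{Pos}. $\Box$
\medskip

Let $\bar\vphi_Q$ be the mean of $\vphi$ over a cube $Q$. The discrete Sobolev inequality bounds the squared $\ell^{2d/(d-2)}(Q)$ norm of $\vphi-\bar\vphi_Q$ by $C\sum(\vphi_x-\vphi_y)^2$, summed over the bonds of $Q$. Together with H\"older's inequality and Lemma \ref{Cond}, it gives
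\begin{align}
\sum_{y\in W}(\vphi_y-\bar\vphi_Q)^2\le Cj^{-2}|W|^{2/d}\E_h(\vphi)\qquad\text{if $W\subset Q$ and $h=1$ on $Q$}.\label{Sob}
\end{align}

\subsection{Proof of Theorem \ref{Pin}}

We may assume that $\eps$ is smaller than a constant depending on $d$, and we put $\omega=2\sqrt\eps$. We choose $\kappa$ so that \eqref{Range} implies
\begin{align}
\beta^{-1}\le\eps j^2X/32.\label{Temp}
\end{align}
Fix a cube $Q_*$ of side $R$. For $0\le\mu\le1$, let
\begin{align*}
\F_\mu=\{h\in[\mu,1]^\Lambda: h=1\text{ on }Q_*\},\qquad \bar q(\mu)=\max_{h\in\F_\mu}\max_xq_x(h).
\end{align*}
Our aim is to show that $\bar q(\mu)\le\eps$ implies $\bar q(\mu)\le\eps/2$. We do this by adding auxiliary fields and removing them again. The idea of closing an estimate over all arrangements of pins is taken from \cite{OpenAI}.

{\it In Lemmas \ref{Flow}--\ref{Improve}, we assume that $\mu>0$, $\bar q(\mu)\le\eps$ and $h\in\F_\mu$.} Every field that occurs below belongs to $\F_\mu$. Hence $m_x\ge\frac12-\eps$ and $w_x\le\omega$ throughout.

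\begin{lemm}\label{Flow}
Suppose that $h\ge\lambda>0$ on $\Omega\subset\Lambda$. For every $\vphi$, there is a $\vphi'$ which agrees with $\vphi$ outside $\{x\in\Omega:h_x<1\}$ and satisfies
\begin{align*}
\E_{h\vee\one_\Omega}(\vphi')\le\lambda^{-2\omega}\E_h(\vphi),\qquad\|\vphi'-\vphi\|^2\le C\lambda^{-1}\E_h(\vphi).
\end{align*}
\end{lemm}
{\it Proof.} For $0\le t\le\log(1/\lambda)$, let $h(t)=h\vee\lambda e^t\one_\Omega$ and $\Omega_t=\{x\in\Omega:h_x<\lambda e^t\}$. Starting from $\vphi$, solve
\begin{align*}
\dot\vphi=-\tfrac12\one_{\Omega_t}(\vphi-P\vphi),
\end{align*}
where $P$ belongs to $h(t)$. Put $e(t)=\E_{h(t)}(\vphi(t))$. The motion of $\vphi$ contributes $-\sum_{x\in\Omega_t}h_x(t)m_x(\vphi-P\vphi)_x^2$ to $\dot e$. This cancels the first term of \eqref{K2}. By \eqref{Sum}, we obtain $\dot e\le2\omega e$ and
\begin{align*}
\|\dot\vphi\|^2\le2\lambda^{-1}e^{-t}e(t)\le2\lambda^{-1}e^{-t/2}e(0).
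\end{align*}
Let $\vphi'$ be the final value of $\vphi(t)$. $\Box$

\begin{lemm}\label{Far}
If $h=1$ on a cube $Q$ of side $R$, then
$(\bar\vphi_Q-\bar\vphi_{Q_*})^2\le j^{-2}R^{-1/2}\E_h(\vphi)$ for all $\vphi$.
\end{lemm}
{\it Proof.} Let $R_n=R^{2^n}$. Choose increasing cubes $Q^n$ and $Q_*^n$ of side $\min(R_n,L)$, starting from $Q^0=Q$ and $Q_*^0=Q_*$. Put $\Omega^n=Q^n\cup Q_*^n$, $\E^n=\E_{h\vee\one_{\Omega^n}}$ and $\Delta_n(\vphi)=\bar\vphi_{Q^n}-\bar\vphi_{Q_*^n}$. We prove
\begin{align}
\Delta_n(\vphi)^2\le j^{-2}R_n^{-1/2}\E^n(\vphi)\qquad\text{for all }\vphi\label{Ind}
\end{align}
by downward induction. If $R_n\ge L$, then $\Delta_n=0$.

Let $r=R_n<L$, so that $j^{-2}\le r$, and assume \eqref{Ind} for $n+1$. We compare the means over the nested cubes by \eqref{Sob}. Since $r^{2-d}\le r^{-1}=R_{n+1}^{-1/2}$, we get
\begin{align}
\Delta_n(\vphi)^2\le Cj^{-2}r^{-1}\E^{n+1}(\vphi)\qquad\text{for all }\vphi.\label{Ind2}
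\end{align}

It remains to remove the field on $\Omega^{n+1}\setminus\Omega^n$. Truncating $\vphi$ at its minimum and maximum on $\Omega^n$ preserves $\Delta_n$ and does not increase $\E^n$. By \eqref{Sob} with $|W|=1$, we may therefore assume that
\begin{align*}
(\max\vphi-\min\vphi)^2\le C\Delta_n(\vphi)^2+Cj^{-2}\E^n(\vphi).
\end{align*}
Let $\lambda=r^{-4d}$ and $h'=h\vee\one_{\Omega^n}\vee\lambda\one_{\Omega^{n+1}}$. By \eqref{K2}, $\partial_x\E\le(\max\vphi-\min\vphi)^2$ for every field. Because $\lambda|\Omega^{n+1}|\le2r^{-2d}$, it follows that
\begin{align*}
\E_{h'}(\vphi)\le2\E^n(\vphi)+Cr^{-2d}\Delta_n(\vphi)^2.
\end{align*}
Now apply Lemma \ref{Flow} to $h'$ and $\Omega^{n+1}$. The function $\vphi'$ agrees with $\vphi$ on $\Omega^n$. Inserting it in \eqref{Ind2}, we find
\begin{align*}
\Delta_n(\vphi)^2\le Cj^{-2}r^{-1+8d\omega}\big\{\E^n(\vphi)+r^{-2d}\Delta_n(\vphi)^2\big\}.
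\end{align*}
If $8d\omega\le1/4$ and $j$ is small, the last term can be absorbed on the left, and \eqref{Ind} follows. $\Box$
\medskip

The next lemma takes the place of an infrared bound. Set $\vartheta=1/(2d)$.

\begin{lemm}\label{IR}
Suppose that $h\ge\lambda>0$ on a cube $Q$ of side $R$. For every $W\subset Q$,
\begin{align}
(\one_W,G\one_W)\le C\lambda^{-C_1\omega}j^{-2}|W|^{2-\vartheta}.\label{IR1}
\end{align}
For every $v\ge0$ supported in $Q$ with $\|v\|_1\le1$,
\begin{align}
(v,Gv)\le C\lambda^{-C_1\omega}j^{-2}\|v\|_\infty^{\vartheta}.\label{IR2}
\end{align}
\end{lemm}
{\it Proof.} To deduce \eqref{IR2} from \eqref{IR1}, write $v=\int_0^{\|v\|_\infty}\one_{\{v>u\}}du$. Then use $|\{v>u\}|\le1/u$ and the triangle inequality for $(v,Gv)^{1/2}$.

We turn to \eqref{IR1}. By \eqref{Ward} and Lemma \ref{Pos},
\begin{align}
G\one_W\le(2u)^{-1}\qquad\text{whenever the field is at least $u$ on $W$}.\label{Row}
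\end{align}
This settles the contribution of $W\cap Q_*$, so we assume that $W$ is nonempty and disjoint from $Q_*$. Let $\nu=\lambda^{4\omega}j^2|W|^{\vartheta-1}$. By \eqref{Row} again, we may assume that $\lambda<\nu$.

For $\lambda\le u\le\nu$, let $G_u$ be the matrix $G$ in the field $h^u=h\vee u\one_W$. Define
\begin{align*}
\theta(u)=2u\|\one_WG_u\one_W\|,\qquad Y(u)=(\one_W,G_u\one_W),
\end{align*}
where the first formula involves the operator norm of $G_u$ restricted to $W$. By \eqref{Row}, $\theta\le1$ and $Y(\nu)\le|W|/(2\nu)$. We have to estimate $Y(\lambda)$.

First we bound $\theta(\nu)$. Let $\vphi$ be supported in $W$. Apply Lemma \ref{Flow} to $h^\nu$ and $W$, and then to $h\vee\one_W$ and $Q$. We obtain a function $\vphi''$ which vanishes on $Q_*$ and satisfies
\begin{align*}
\E_{h\vee\one_Q}(\vphi'')\le\lambda^{-4\omega}\E_{h^\nu}(\vphi),\qquad\|\one_W\vphi''-\vphi\|^2\le C\nu^{-1}\E_{h^\nu}(\vphi).
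\end{align*}
Both $|W|^{2/d}$ and $|W|R^{-1/2}$ are at most $|W|^{1-\vartheta}$. Hence \eqref{Sob} and Lemma \ref{Far} give
\begin{align*}
\|\one_W\vphi''\|^2\le Cj^{-2}|W|^{1-\vartheta}\E_{h\vee\one_Q}(\vphi'')\le C\nu^{-1}\E_{h^\nu}(\vphi).
\end{align*}
Thus $\E_{h^\nu}(\vphi)\ge c_1\nu\|\vphi\|^2$, where we may take $c_1\le1/4$. For $v=h^\nu\vphi$, \eqref{Dir} now yields
\begin{align*}
(v,G_\nu v)\le\sum_{y\in W}\Big(\frac1{2h_y^\nu}-\frac{c_1\nu}{(h_y^\nu)^2}\Big)v_y^2\le\frac{1-2c_1}{2\nu}\|v\|^2,
\end{align*}
since the bracket decreases in $h_y^\nu\ge\nu$. Therefore $\theta(\nu)\le1-2c_1$.

Next we lower $u$. Let $v$ be supported in $W$. We sum \eqref{K3} over the sites where $h^u$ varies, and use $\|\one_WG_uv\|^2\le(2u)^{-1}\theta\,(v,G_uv)$. For almost every $u$, this gives
\begin{align}
-u\frac d{du}(v,G_uv)\le\frac{\theta}{1-2\eps}(v,G_uv)+2\omega(v^2,G_u\one_W).\label{ODE}
\end{align}
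Put $t=\log(\nu/u)$. The function $\theta$ is Lipschitz. Taking for $v$ a top eigenvector and using \eqref{Row}, we get, almost everywhere,
\begin{align*}
\frac{d\theta}{dt}\le-\theta+\frac{\theta^2}{1-2\eps}+2\omega\le-\theta(1-\theta)+3\omega.
\end{align*}
If $3\omega<c_1$, then $\theta$ stays below $1-2c_1$, and so $\theta\le e^{-2c_1t}+3\omega/(2c_1)$. With $v=\one_W$, \eqref{ODE} reads $d\log Y/dt\le2\theta+2\omega$. Integration gives $Y(\lambda)\le C\lambda^{-C\omega}Y(\nu)$, which is \eqref{IR1}. $\Box$
\medskip

We now derive an inequality for $q_x$ that does not use the assumption $\bar q(\mu)\le\eps$. After a rotation by $\pi$ about the first axis, we may suppose that $\gamma_x=1$. Let $b_y=S_y^{(\pm)}$ for $\gamma_y=\pm1$, and let $D_y=b_y^*b_y=\frac12-\gamma_yS_y^{(3)}$. Then $q_y=\la D_y\ra$.

Every Gibbs state satisfies \cite[Theorem 5.3.15]{BR}
\begin{align}
\beta\la A^*[H_h,A]\ra\ge\la A^*A\ra\log\frac{\la A^*A\ra}{\la AA^*\ra}.\label{EEB}
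\end{align}
For $A=b_x$, the right hand side is at least $-1$, and
\begin{align*}
b_x^*[H_h,b_x]=-h_xD_x+JD_xs_x^{(3)}-\tfrac J2S_x^{(-)}s_x^{(+)}.
\end{align*}
Let $p=\chi/X$, a probability vector. Lemma \ref{Resp} gives
\begin{align}
h_xq_x+j^2X\big\{\tfrac12q_x-\mathcal{C}(p)\big\}\le\beta^{-1}+Cj(j+h_x),\label{Bal}
\end{align}
where
\begin{align*}
\mathcal{C}(v)=\sum_yv_y\Big(\la D_xD_y\ra+\tfrac12\gamma_y\la S_x^{(-)}S_y^{(+)}\ra\Big).
\end{align*}
Since $|\mathcal{C}(p)|\le3/2$, \eqref{Temp} and \eqref{Bal} imply, for every site with $h_x>0$,
\begin{align}
q_x\le Cj+Cj^2X/h_x.\label{Strong}
\end{align}

\begin{lemm}\label{Improve}
We have $q_x(h)\le\eps/2$ for all $x$.
\end{lemm}
{\it Proof.} Let $Q$ be a cube of side $R$ centered at $x$ up to one lattice spacing, and let $\lambda_0=j^{20d}$. We first work in the field $h'=h\vee\lambda_0\one_Q$.

For $v\ge0$, we have
\begin{align}
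|\mathcal{C}(v)|\le\tfrac32\sqrt{q_x}\sum_yv_y\sqrt{q_y}+\|v\|.\label{Rough}
\end{align}
This follows from the Schwarz inequality. On the odd sublattice, where $S_y^{(+)}=b_y^*$, we also use $\la bb^*\ra\le\la b^*b\ra+\|v\|^2$ for $b=\sum_{\gamma_y=-1}v_yb_y$.

Let $0<\xi<1$, and split $p=p^1+p^2+p^3$ as follows. We set $p^1_y=X^{-1}\int_0^{j^{-\xi}}g_t(y)^2dt$. The vector $p^3$ is the restriction of $p-p^1$ to $\{y\in Q:h_y'\le j^2X^2\}$, and $p^2$ is the rest. By \eqref{Band}, $\|p\|^2\le\|p\|_\infty\le C/X=o(1)$.

By \eqref{Band}, we can fix $\xi=\xi(d)$ such that $\|p^1\|_1\le1/24$. Then \eqref{Rough} gives $|\mathcal{C}(p^1)|\le\eps/16+o(1)$.

The mass of $p$ outside $Q$ is $O(j^3)$ by \eqref{Band}. On the remaining sites in the support of $p^2$, we have $q_y\le C/X$ by \eqref{Strong}. Thus $\mathcal{C}(p^2)=o(1)$.

For the third part, let $\Phi^{(\alpha)}=\sum_yp^3_y\gamma_yS_y^{(\alpha)}$. By \eqref{K1}, the susceptibility of each $\Phi^{(\alpha)}$ is at most $(p^3,Gp^3)$. Since $\|p^3\|_\infty\le Cj^\xi$, Lemma \ref{IR} gives
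\begin{align*}
(p^3,Gp^3)\le Cj^{-2+\xi\vartheta/2},
\end{align*}
provided that $20dC_1\omega\le\xi\vartheta/2$. Each term of $H_{h'}$ contains at most one localized spin, so Lemma \ref{Resp} yields
\begin{align*}
\la[\Phi^{(\alpha)},[H_{h'},\Phi^{(\alpha)}]]\ra\le\sum_y(p_y^3)^2\Big(h_y'+j\sum_{\alpha'}|\la S_y^{(\alpha')}s_y^{(\alpha')}\ra|\Big)\le Cj^2X^2.
\end{align*}
By the Falk--Bruch inequality \cite{FB,DLS}, a self-adjoint operator with susceptibility $u_1$ and expected double commutator $u_2$ has variance at most $u_1/\beta+\frac12\sqrt{u_1u_2}$. Hence each $\Phi^{(\alpha)}$ has variance $o(1)$. As $\la\Phi^{(1)}\ra=\la\Phi^{(2)}\ra=0$, we conclude that
\begin{align*}
\mathcal{C}(p^3)=q_x\sum_yp_y^3q_y+o(1)\le\eps^2+o(1).
\end{align*}

Now return to \eqref{Bal}. Either $q_x\le Cj$, or the terms containing $h_x'$ can be dropped. In both cases, for $\eps\le1/16$,
\begin{align*}
q_x(h')\le2\Big(\frac\eps{16}+\eps^2+\frac\eps{32}\Big)+o(1)\le\frac5{16}\eps+o(1).
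\end{align*}

It remains to remove the auxiliary field. Along $h\vee\lambda\one_Q$, \eqref{K1} and Lemma \ref{Pos} give $|dq_x/d\lambda|\le(\one_Q,G\one_Q)$. Since $C_1\omega\le1/2$, \eqref{IR1} implies
\begin{align*}
|q_x(h)-q_x(h')|\le Cj^{-2}R^{2d}\int_0^{\lambda_0}\lambda^{-1/2}d\lambda\le Cj^{4d-2}.
\end{align*}
Thus $q_x(h)\le\eps/2$ for small $j$. $\Box$

\begin{flushleft}
{\it Completion of the proof of Theorem \ref{Pin}}
\end{flushleft}
The constants $\xi$, $c_1$ and $C_1$ depend only on $d$. We choose $\eps$ small in terms of them, then $\kappa$, then $J_0$, and finally $L_0\ge R$.

For fixed $L$ and $\beta<\infty$, the function $\bar q$ is continuous on $[0,1]$. By \eqref{Strong}, $\bar q(1)\le Cj\le\eps/2$. By Lemma \ref{Improve}, $\bar q(\mu)\notin(\eps/2,\eps]$ for $\mu>0$. Therefore $\bar q(0)\le\eps/2$. The case $\beta=\infty$ follows by taking the limit. $\Box$

\subsection{Proof of Theorem \ref{Neel}}\label{PfNeel}

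The function $\mathsf{F}(h)=\beta^{-1}\log\Tr\,e^{-\beta H_h}$ is convex, and $\partial_x\mathsf{F}=m_x\in[-\frac12,\frac12]$. For $0<\lambda\le1$, Theorem \ref{Pin} gives
\begin{align*}
\lambda\la M^{(3)}\ra_{\beta,\lambda\one_\Lambda}&\ge\mathsf{F}(\lambda\one_\Lambda)-\mathsf{F}(0)\\
&\ge\mathsf{F}(\lambda\one_\Lambda\vee\one_{Q_*})-\mathsf{F}(\one_{Q_*})-R^d\\
&\ge(\tfrac12-\eps)\lambda(|\Lambda|-R^d)-R^d.
\end{align*}
This is uniform in $\beta$ and proves \eqref{SSB}.

For Remark \ref{Rem} (iii), note that the electron number minus $|\Lambda|$ equals $N\otimes1-1\otimes N$ on the range of $\Pi$. The proof of Lemma \ref{Pos} shows that its characteristic function is nonnegative. Hence $|\Lambda|$ is a most probable electron number. Restricting the trace to this sector changes $\mathsf{F}$ by at most $\beta^{-1}\log(2|\Lambda|+1)$, so the preceding argument still applies.

Next let $h=\lambda\one_{Q_*}$. The bound \eqref{K1} extends to this field by continuity, and it gives $\lambda\,dm_x/d\lambda=(G^\parallel h)_x\le(Gh)_x=m_x$. Thus $m_x/\lambda$ is nonincreasing. Let $G_0$ be the susceptibility matrix at $h=0$, where $m=0$ and $G^\parallel=G$. Comparing $\lambda=1$ with $\lambda\downarrow0$, we obtain $(G_0\one_{Q_*})_x\ge\frac12-\eps\ge\frac13$ for all $x$. By translation invariance,
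\begin{align*}
\beta\la(M^{(1)})^2\ra_{\beta,0}\ge(\one_\Lambda,G_0\one_\Lambda)=\frac{|\Lambda|}{R^d}(\one_\Lambda,G_0\one_{Q_*})\ge\frac{|\Lambda|^2}{3R^d}.
\end{align*}
Summing over the three components, we get \eqref{LRO}. $\Box$

\subsection{Proof of Theorem \ref{Upper}}

Apply \eqref{EEB} to $A=b_x^*$. The right hand side is $(1-q_x)\log\{(1-q_x)/q_x\}\ge1-2q_x=2m_x$. By Lemma \ref{Resp}, the left hand side is at most $C\beta(h_x+j^2X)$. We take $h=\lambda\one_\Lambda$, let $L\to\infty$, and then let $\lambda\downarrow0$. $\Box$

\end{document}
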